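# Rational chain connectedness of F-pure log Fano pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a log Fano pair with sharply F-pure singularities is rationally chain connected, in every dimension and every positive characteristic. No global Frobenius splitting is assumed. We also prove that the components of augmented base loci of adjoint divisors on sharply F-pure pairs are uniruled. The proofs use neither resolution of singularities nor the minimal model program.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. A *pair* $(X,\Delta)$ consists of a normal projective variety $X$ and an effective $\mathbb Q$-divisor $\Delta$ with $K_X+\Delta$ $\mathbb Q$-Cartier. It is *sharply F-pure* at a point if, for some $e>0$, the map
$$\mathcal O_X\to F^e_*\mathcal O_X(\lceil (p^e-1)\Delta\rceil)$$
splits near that point. It is *strongly F-regular* if, for every effective divisor $E$, such local splittings exist with $\lceil (p^e-1)\Delta\rceil+E$ in place of $\lceil (p^e-1)\Delta\rceil$. These are the Frobenius analogues of log canonical and klt singularities. Write $\mathrm{NF}(X,\Delta)$ for the closed set where the pair is not sharply F-pure.

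A projective variety is *rationally chain connected* (RCC) if any two points are joined by a chain of rational curves.

### Previous results

Over $\mathbb C$, Zhang [Z] proved that $X$ is rationally connected if $(X,\Delta)$ is klt and $-(K_X+\Delta)$ is nef and big. Hacon and McKernan [HM] generalized this. In characteristic $p$, the following varieties were known to be RCC:

* smooth Fano varieties, by Campana [Ca] and Kollár–Miyaoka–Mori [KMM];
* globally F-regular threefolds for $p\ge 11$ [GLP+], and threefolds that are of Fano type [GNT] or globally $+$-regular [OPT+] for $p>5$;
* globally F-regular varieties of any dimension, by the recent theorem of Jovinelly, Lehmann and Riedl [JLR, Theorem 1.1].

Global F-regularity is a strong global restriction. It fails even for some smooth Fano varieties, such as the Fermat cubic surface in characteristic $2$. To my knowledge, the analogue of Zhang's theorem under a local Frobenius hypothesis was open in every dimension at least four. We prove it.

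### New results

**Theorem A.** *Let $(X,\Delta)$ be a pair with $-(K_X+\Delta)$ ample. If it is sharply F-pure, then $X$ is rationally chain connected. Otherwise every point of $X$ is joined to $\mathrm{NF}(X,\Delta)$ by a chain of rational curves.*

**Corollary B.** *If $(X,\Delta)$ is strongly F-regular and $-(K_X+\Delta)$ is nef and big, then $X$ is rationally chain connected.*

Every projective globally F-regular variety has a boundary that makes it a strongly F-regular log Fano pair [SS, Theorem 4.3]. Thus Theorem A contains both the smooth case and [JLR, Theorem 1.1]. Its proof uses neither.

The word "chain" cannot be dropped from Theorem A, as the cone over an ordinary plane cubic shows. Separable rational connectedness fails even for smooth Fano varieties [WW]. We do not settle the case of klt pairs that are not F-pure.

The method also gives a positive characteristic version of theorems of Takayama [Ta] and Boucksom–Broustet–Pacienza [BBP].

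**Theorem C.** *Let $(X,\Delta)$ be a pair and $M$ an ample $\mathbb Q$-divisor. Every irreducible component of the augmented base locus $\mathbf B_+(K_X+\Delta+M)$ that is not contained in $\mathrm{NF}(X,\Delta)$ is uniruled.*

### The method

Zhang's idea is to subtract from $-(K_X+\Delta)$ a divisor pulled back from the base of the maximal rationally connected fibration. He feeds what remains into a positivity theorem for direct images of dualizing sheaves, and concludes with the Miyaoka–Mori criterion.

We make the same subtraction, and continue until a base locus reaches a general fibre. The direct image we use is the one under Frobenius. We apply bend-and-break on a component of the base locus instead of on the base, so no rational curve has to be lifted.

The main new tool is an extension theorem for algebras closed under a Cartier operator (Theorem 3.1). Its iteration is modelled on that of Siu [Si] and Păun [Pa]. A compactness argument on valuations replaces resolution of singularities.

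## 2. Quoted results

The letters $q,Q$ denote powers of $p$ greater than $1$. An additive map $\phi$ is *$q^{-1}$-linear* if $\phi(a^qb)=a\phi(b)$. In (F1) and (F2), $V$ is a projective variety over an algebraically closed field, and degrees are taken with respect to an ample divisor $L$.

**(F1) Bend-and-break** ([MM]; [De, Proposition 3.5]). Let $\iota:C\to V$ be a nonconstant map from a smooth projective curve, and let $P\subset C$ be finite and nonempty. If $\dim_{[\iota]}\mathrm{Mor}(C,V;\iota|_P)\ge1$, then some rational curve of degree at most $2(L\cdot C)/\#P$ meets $\iota(P)$.

**(F2) Specialization** ([De, Lemma 3.7]; [Ko, II.2]). The union of the rational curves of degree at most $\delta$ is closed in $V$. The set of pairs of points that are equal or joined by a chain of rational curves of total degree at most $\delta$ is closed in $V\times V$. Both sets are compatible with extension of the algebraically closed ground field.

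**(F3) Duality** ([BDPP]; in any characteristic, [Da, Theorem 1.4]). A $\mathbb Q$-Cartier divisor $D$ on a projective variety $Y$ of dimension $d$ is pseudo-effective if $\mu^*D\cdot H_1\cdots H_{d-1}\ge0$ for all projective birational $\mu:Y'\to Y$ and all very ample $H_i$ on $Y'$.

**(F4) The maximal RCC fibration** ([Ko, IV.5.2 and IV.5.2.1]). Let $X$ be normal and projective, with $k$ uncountable. There is a proper surjective morphism $\pi:X^0\to Y^0$ from a dense open subset of $X$ whose general fibre is RCC, and such that every rational curve meeting a very general fibre lies in that fibre.

**(F5) The Cartier operator** (see [BK, §1.3]). Let $K/k$ be a function field of dimension $d$, and $q=p^e$. The iterated Cartier operator $\mathrm{Car}^e:\Omega^d_{K/k}\to\Omega^d_{K/k}$ is $q^{-1}$-linear, and
$$\mathrm{Car}^e\big((y_1\cdots y_d)^{q-1}dy_1\wedge\dots\wedge dy_d\big)=dy_1\wedge\dots\wedge dy_d .$$
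A nonzero $d$-form $\eta$ defines a map $\phi:K\to K$ by $\phi(h)\eta=\mathrm{Car}^e(h\eta)$. Every $q^{-1}$-linear map $K\to K$ is $\phi(a\,\cdot)$ for some $a\in K$.

If $\eta$ trivializes the canonical bundle of a smooth affine model $\operatorname{Spec}B$, the same description holds for maps $B\to B$, with $a\in B$. Since $B$ is strongly F-regular, for each $0\ne b\in B$ there are then $m>0$ and $b'\in B$ with $\phi^m(bb')=1$.

## 3. An extension theorem

Let $K/k$ be a function field of dimension $d$. A *system* is a nonzero finite-dimensional $k$-subspace of $K$. It is *birational* if the ratios of its elements generate $K$ over $k$. Products of subspaces mean spans of products. A birational system $G$ defines a projective model
$$V_G=\operatorname{Proj}\bigoplus_{j\ge0}G^j,$$
on which we measure degrees by $\mathcal O(1)$.

**Theorem 3.1.** *Let $d\ge1$. Let $(R_\gamma)_{\gamma\in\mathbb Z^2}$ be finite-dimensional subspaces of $K$ with $R_\gamma R_{\gamma'}\subset R_{\gamma+\gamma'}$, at least one of which is a birational system. Fix $\beta\in\mathbb Z^2$, and assume the following.*

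*(a) There are a birational system $G$ and a nonzero $q^{-1}$-linear map $\phi:K\to K$ with $\phi(G\,R_{q\gamma+\beta})\subset R_{\gamma+\beta}$ for all $\gamma$.*

*(b) For each $\gamma_0$ there are $Q$ and a nonzero $Q^{-1}$-linear map $\psi:K\to K$ with $\psi(R_{Q\gamma+\gamma_0})\subset R_{\gamma+\beta}$ for all $\gamma$.*

*(c) Some closed point of $V_G$ lies on no rational curve of degree at most $2d(q-1)$.*

*Then $R_{m\beta}$ is a birational system for some $m>0$.*

The proof occupies this section. Put $V=V_G$ and $L=\mathcal O_V(1)$.

If $V$ were smooth, (c) would make $K_V+L/(q-1)$ big, and the Cartier operators would let us gain this divisor each time the degree increases by $\beta$. Since $V$ may be very singular, we replace the canonical divisor and the gain by two kinds of functions on valuations, and compare them.

### 3.1. Charts and steps

A *valuation* means a real valuation $w:K^\times\to\mathbb R$ that is trivial on $k$. The trivial valuation is allowed. For a system $W$, put
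$$\|W\|_w=-\min\{w(z):0\ne z\in W\}.$$
The minimum is attained on any basis.

We call $y=(y_1,\dots,y_d)\in K^d$ *coordinates* if $dy:=dy_1\wedge\dots\wedge dy_d\neq0$. Coordinates form a separating transcendence basis, so every $z\in K$ has a unique expansion
$$z=\sum_{\alpha\in\{0,\dots,p-1\}^d}\Lambda_\alpha(z)^p\,y^\alpha .$$
The maps $\Lambda_\alpha$ are $p^{-1}$-linear. With $\partial_i=\partial/\partial y_i$, the identity $(p-1)!=-1$ gives
$$\Lambda_\alpha(z)^p=(-1)^d\,\partial_1^{p-1}\cdots\partial_d^{p-1}\big((y_1\cdots y_d)^{p-1}y^{-\alpha}z\big).\tag{1}$$

The next lemma is a form of Christol's finiteness theorem [Ch].

**Lemma 3.2.** *Every finite subset of $K$ lies in a system stable under all the $\Lambda_\alpha$.*

*Proof.* Let $Y$ be a normal projective model of $K$. Since $F_*\mathcal O_Y$ is coherent, there is an effective Cartier divisor $D$ with $\Lambda_\alpha(\mathcal O_Y)\subset\mathcal O_Y(D)$ for all $\alpha$. Enlarge $D$ so that $H^0(Y,pD)$ contains the given set. This space is stable, because $\Lambda_\alpha(\mathcal O_Y(pD))\subset\mathcal O_Y(2D)\subset\mathcal O_Y(pD)$. ∎

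A *chart* $\chi=(y,W)$ consists of coordinates $y$ and a system $W$ such that:

* $W$ is stable under the operators $\Lambda_\alpha$ attached to $y$;
* $W$ contains $y_1,\dots,y_d$, and contains $G/g$ for some $0\ne g\in G$.

In particular $1\in W$, so $\|W\|_w\ge0$. Fix a chart $\chi_0=(x,W_0)$ and put $\eta=dx$. For any chart define
$$\kappa_\chi(w)=-w(dy/\eta)+pd(d+1)\,\|W\|_w .$$

By (F5), after replacing $(\phi,G)$ with $(\phi(a^{-1}\cdot),aG)$ for a suitable $a$, we may assume that $\phi(h)\eta=\mathrm{Car}^e(h\eta)$, where $q=p^e$. This changes neither $V$ nor the charts. For any coordinates $y$ and any $f\in K$ we then have
$$\phi\left(f^q\Big(\frac{y_1\cdots y_d}{dy/\eta}\Big)^{q-1}\right)=f.\tag{2}$$

A *step* of level $Q$ is a pair $\sigma=(u,f)\in(K^\times)^2$ such that $f=\psi(u)$ for some $Q^{-1}$-linear map $\psi:K\to K$ satisfying
$$\psi(R_{Q\gamma})\subset R_{\gamma+\beta}\quad\text{for all }\gamma .$$
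Define
$$\tau_\sigma(w)=-w(f)+\min\{0,w(u)\}.$$
If $(u,f)$ is a step of level $Q$, then:

* **(S1)** $(a^Qu,af)$ is a step for every $a\in K^\times$;
* **(S2)** $(u,\phi(gf))$ is a step for every $g\in G$ with $\phi(gf)\neq0$.

For (S2), use the map $\phi(g\,\psi(\cdot))$ and hypothesis (a). By (b) and (S1) there is a step of the form $\sigma_0=(u_0,1)$.

Choose $n>0$ and $0\ne g_*\in G^n$ so that the affine open set $U=\operatorname{Spec}B\subset V$, where $B=k[G^n/g_*]$, has the following properties:

* $U$ is smooth, and $x$ defines an étale map $U\to\mathbb A^d$;
* $B$ contains $W_0$, $G$ and $u_0$, and some element of $G$ is a unit of $B$.

Put $|w|=\|G^n/g_*\|_w\ge0$. If $|w|=0$, then $w\ge0$ on $B$. Hence
$$|w|=0\quad\Longrightarrow\quad\kappa_{\chi_0}(w)=\|G\|_w=\tau_{\sigma_0}(w)=0.\tag{3}$$

### 3.2. Comparing charts and steps

In the next proof we choose integral coordinates whose volume form is almost maximal, as in Temkin's Kähler seminorm [Te].

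**Lemma 3.3.** *For every nontrivial valuation $v$ and every $\epsilon>0$, there are a chart $\chi$ and a step $\sigma$ with*
$$\kappa_\chi(v)+\frac{\|G\|_v}{q-1}<\tau_\sigma(v)+\epsilon .$$

*Proof.* Let $(\mathcal O_v,\mathfrak m_v)$ be the valuation ring. Let $J$ be the set of $f$ such that $(u,f)$ is a step for some $u\in\mathcal O_v$. For such a step, $\tau_\sigma(v)=-v(f)$.

By (S1), $J$ is nonempty, and if $f\in J$ and $v(f')\ge v(f)$ then $f'\in J$. Put $j=\inf v(J)$. If $j=-\infty$, the lemma holds with any chart. Assume that $j$ is finite.

Let $\lambda$ be the positive generator of $v(K^\times)$ if this group is discrete, and let $\lambda=0$ if it is dense. Choose $g\in G$ with $v(g)=-\|G\|_v$. Call coordinates *integral* if they lie in $\mathcal O_v^d$. Integral coordinates exist, since a coordinate can be replaced by its inverse.

Take integral coordinates $y$ and $f\in K^\times$ with $v(f)<j$. By (2), the element
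$$h=g^{-1}f^q\Big(\frac{y_1\cdots y_d}{dy/\eta}\Big)^{q-1}$$
satisfies $\phi(gh)=f\notin J$. By (S2), $h\notin J$, so $v(h)\le j-\lambda$. We can take $v(f)$ equal to, or arbitrarily close to, $j-\lambda$. It follows that
$$j-\lambda+v(y_1\cdots y_d)\le v(dy/\eta)-\frac{\|G\|_v}{q-1}.\tag{4}$$

Thus $v(dy/\eta)$ has a finite infimum $i_0$ over all integral coordinates. In the discrete case put $a=1$. In the dense case choose $a\in K^\times$ with $v(a)$ positive and small. In either case, choose integral coordinates $y$ with
$$v(dy/\eta)\le i_0+p\,v(a).$$
Replacing $y_i$ by $z\in\mathcal O_v$ multiplies $dy$ by $\partial_iz$. Therefore
$$a^p\,\partial_i(\mathcal O_v)\subset\mathcal O_v\quad\text{for all }i.\tag{5}$$

We may also arrange that $v(y_1\cdots y_d)\ge\lambda$. This is automatic in the dense case. In the discrete case let $\varpi$ be a uniformizer. If every $\partial_i\varpi$ lay in $\mathfrak m_v$, then every $\partial_i$ would preserve $\mathfrak m_v$. By (1), all $\Lambda_\alpha(\varpi)$ would lie in $\mathfrak m_v$, giving $\varpi\in\mathfrak m_v^p$, which is false. So some $\partial_i\varpi$ is a unit. Replacing $y_i$ by $\varpi$ leaves $v(dy/\eta)$ unchanged, and hence (5) holds for the new coordinates too.

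Put $b=a^{d(p-1)}$. Since $a^p$ commutes with the $\partial_i$, equations (1) and (5) give $b\,\Lambda_\alpha(\mathcal O_v)\subset\mathcal O_v$. Hence
$$\Lambda_\alpha(b^{-p}\mathcal O_v)\subset b^{-2}\mathcal O_v\subset b^{-p}\mathcal O_v .$$
Let $W$ be the smallest stable subspace containing the $y_i$ and $G/g$. It is finite-dimensional by Lemma 3.2, and it lies in $b^{-p}\mathcal O_v$. So $\chi=(y,W)$ is a chart with $\|W\|_v\le p\,v(b)$. By (4),
$$\kappa_\chi(v)+\frac{\|G\|_v}{q-1}\le-j+p^2d(d+1)\,v(b).$$
The last term can be made arbitrarily small, and there are steps with $\tau_\sigma(v)$ arbitrarily close to $-j$. ∎

**Lemma 3.4.** *For every $\epsilon>0$ there is a finite set $\Sigma$ of charts and steps, containing $\chi_0$ and $\sigma_0$, such that every valuation $w$ satisfies*
$$\min_{\chi\in\Sigma}\kappa_\chi(w)+\frac{\|G\|_w}{q-1}\le\max_{\sigma\in\Sigma}\tau_\sigma(w)+\epsilon|w|.\tag{6}$$

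*Proof.* Suppose that for each such finite set $\Sigma$ some valuation $w_\Sigma$ violates (6). By (3), $|w_\Sigma|>0$. All terms are homogeneous in $w$, so we may assume $|w_\Sigma|=1$.

Order the sets $\Sigma$ by inclusion. By compactness of $[-\infty,\infty]^{K^\times}$, there is a subnet $(w_i)$ that converges pointwise. For each fixed chart $\chi$ and step $\sigma$, we eventually have
$$\kappa_\chi(w_i)+\frac{\|G\|_{w_i}}{q-1}>\tau_\sigma(w_i)+\epsilon.\tag{7}$$
For each $0\neq b\in B$, the numbers $w_i(b)$ are bounded below, because $|w_i|=1$. There are two cases.

*Case 1: $\lim w_i(b)$ is finite for all $0\ne b\in B$.* Then the limit $v$ is finite on $K^\times$ and is a valuation. It is nontrivial because $|v|=1$. Each term of (7) is a continuous function of finitely many values of $w_i$. Passing to the limit contradicts Lemma 3.3.

*Case 2: $w_i(b)\to+\infty$ for some $0\ne b\in B$.* Let $g\in G$ be a unit of $B$, and put $\phi_g=\phi(g\,\cdot)$. Each iterate $\phi_g^m$ is $\phi^m$ precomposed with multiplication by a unit. So by (F5) there are $m>0$ and $b'\in B$ with $\phi_g^m(bb')=1$.

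Apply (S1) to $\sigma_0$ with $a=bb'$, and then apply (S2) $m$ times. We obtain a step $(u,1)$, say of level $Q$, with $u\in bB$. In particular $w_i(u)\to+\infty$.

Some basis element $z$ of $G^n/g_*$ has $w_i(z)\to-1$. For each $N>0$, the step $\sigma=(z^{NQ}u,z^N)$ then has $\tau_\sigma(w_i)\to N$. But for $\chi=\chi_0$ the left side of (7) is bounded above, since $W_0$ and $G$ lie in $B$. This contradicts (7) for large $N$. ∎

### 3.3. Charts and deformations of curves

A *test curve* is a nonconstant morphism $\iota:C\to V_{k'}$, where $k'\supset k$ is algebraically closed and $C$ is a smooth projective connected curve over $k'$, such that the generic point of $C$ maps to the generic point of $V$.

A test curve gives an embedding $\iota^*:K\to k'(C)$. Each closed point $c\in C$ therefore gives a valuation $w_c=\operatorname{ord}_c\circ\,\iota^*$. We have
$$\sum_c\|G\|_{w_c}=L\cdot C,\qquad\sum_c|w_c|=n\,L\cdot C.\tag{8}$$

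**Lemma 3.5.** *Let $C$ be a test curve. For each closed point $c$ choose a chart $\chi_c$, equal to $\chi_0$ for all but finitely many $c$. Then*
$$\sum_c\kappa_{\chi_c}(w_c)\ge-\frac{2d}{2d(q-1)+1}\,L\cdot C.$$

*Proof.* The sum is finite by (3). Denote it by $-s$. We construct a smooth formal scheme over $C$ that maps to $V_{k'}$ and has a section with normal bundle of degree $s$.

*The formal scheme.* Let $C^0$ be the open set of points $c$ with $\chi_c=\chi_0$ and $\iota(c)\in U_{k'}$. Let $\mathfrak V^0$ be the completion of $C^0\times U_{k'}$ along the graph of $\iota$.

Let $c\notin C^0$, and write $\chi_c=(y,W)$. Let $\varpi$ be a local parameter at $c$, and put $m=p(d+1)\|W\|_{w_c}$, a nonnegative integer. Choose an affine neighbourhood $C_c\subset C^0\cup\{c\}$ of $c$ on which $\varpi$ generates the ideal of $c$. Take it small enough that $\iota(C_c\setminus\{c\})$ lies in the open set where the elements of $W$ are regular and $y$ is étale.

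The functions
$$t_i=(y_i-\iota^*y_i)/\varpi^m$$
identify $\mathfrak V^0$, over $C_c\setminus\{c\}$, with the completion of affine $d$-space along its zero section. Use them to glue in the corresponding completion over $C_c$. Doing this for each $c\notin C^0$ gives a smooth formal scheme $\mathfrak V\to C$ with a zero section.

Let $\mathcal N$ be the normal bundle of this section. The form $\eta$ gives a rational section of $\det\mathcal N^\vee$ that generates it on $C^0$. At $c\notin C^0$ its order is $-w_c(dy/\eta)+md=\kappa_{\chi_c}(w_c)$. Hence $\deg\mathcal N=s$.

*The projection $\mathfrak V^0\to V_{k'}$ extends to $\mathfrak V$.* Work at $c\notin C^0$, and let $z\in W$. Since $W$ is stable, for every $Q$ we can write
$$z=\sum_{\alpha\in\{0,\dots,Q-1\}^d}z_\alpha^Q\,y^\alpha\qquad\text{with }z_\alpha\in W.$$
The expansion of $z$ as a power series in $t$ therefore satisfies
$$z\equiv\sum_\alpha(\iota^*z_\alpha)^Q(\iota^*y+\varpi^mt)^\alpha\pmod{(t_1,\dots,t_d)^Q}.$$
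Consider a monomial in $t$ of degree $l\ge1$, and choose $Q$ with $l<Q\le pl$. Its coefficient has order at $c$ at least
$$ml-(d+1)Q\,\|W\|_{w_c}\ge0 .$$
So only the constant term of the series can have a pole at $c$.

Apply this to a basis of $G/g\subset W$ containing $1$. Multiply all the resulting series by the smallest power of $\varpi$ that makes their constant terms regular. We get series with regular coefficients, whose constant terms have no common zero on $C_c$. They satisfy the homogeneous equations of $V$, so they define the extension.

*Deforming the section.* Let $P\subset C^0$ be finite and nonempty. Consider deformations of the zero section over local Artin $k'$-algebras that are constant on $P$. Locally on $C$ they are $d$-tuples of nilpotent functions vanishing on $P$. They lift locally along small extensions, and the local lifts form a torsor under $\mathcal N(-P)$.

This functor preserves fibre products, has tangent space $H^0(\mathcal N(-P))$, and has obstruction space $H^1(\mathcal N(-P))$. By the usual obstruction estimate [Ko, I.2], it is pro-represented by a complete local ring of dimension at least
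$$h^0(\mathcal N(-P))-h^1(\mathcal N(-P))=s+d(1-g_C-\#P),$$
where $g_C$ is the genus of $C$.

If this number is positive, there is a nonconstant formal one-parameter deformation. It is already nonconstant over $C^0$, where sections of $\mathfrak V$ are graphs of maps to $V_{k'}$. So the induced deformation of $\iota$ is nonconstant, and $\dim_{[\iota]}\mathrm{Mor}(C,V_{k'};\iota|_P)\ge1$.

*Bend-and-break.* We may assume $s>0$. Precompose $\iota$ with the $k'$-linear Frobenius of degree $Q$. This keeps the genus and multiplies every $w_c$ by $Q$. Hence it multiplies $s$ and $L\cdot C$ by $Q$.

Apply the construction above to the new curve, with $\#P=\lfloor Qs/d\rfloor-g_C$ and $Q$ large. By (c) and (F2), we can choose $P$ so that no rational curve of degree at most $2d(q-1)$ meets its image. Then (F1) gives
$$2d(q-1)+1\le\frac{2Q\,L\cdot C}{\lfloor Qs/d\rfloor-g_C}.$$
Letting $Q\to\infty$ proves the lemma. ∎

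### 3.4. Proof of Theorem 3.1

Put
$$\rho=\frac1{q-1}-\frac{2d}{2d(q-1)+1}>0,$$
and take $\Sigma$ from Lemma 3.4 with $\epsilon=\rho/(2n)$.

Choose a normal projective birational model $Y\to V$ on which $u$ defines a morphism to $\mathbb P^1$ for every step $\sigma=(u,f)\in\Sigma$. Let
$$\mathcal I_\sigma=\mathcal O_Y\cap u^{-1}\mathcal O_Y$$
be the ideal of the polar divisor of $u$. After a further normalized blow-up, there is a Cartier divisor $E$ on $Y$ with
$$\sum_{\sigma=(u,f)\in\Sigma}f\,\mathcal I_\sigma=\mathcal O_Y(E)\subset K.\tag{9}$$

**The divisor $E$ is big.** Every test curve lifts to $Y_{k'}$, and (9) gives
$$E\cdot C=\sum_c\max_{\sigma\in\Sigma}\tau_\sigma(w_c).$$
Where $|w_c|>0$, let $\chi_c$ attain the minimum in (6). Elsewhere put $\chi_c=\chi_0$. Summing over $c$ and using (3), (6), (8) and Lemma 3.5, we get
$$E\cdot C\ge\tfrac{\rho}{2}\,L\cdot C.$$

Let $Y'\to Y$ and $H_1,\dots,H_{d-1}$ be as in (F3). The incidence variety in $Y'\times\prod|H_i|$ is irreducible. So the normalization of each reduced component of the geometric generic complete intersection is a test curve. By (F3), $E-\frac\rho2L$ is pseudo-effective on $Y$. Hence $E$ is big.

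**Each increase of the degree by $\beta$ gains $E$.** Choose $m_0>0$ such that $W=H^0(Y,m_0E)$ is birational. By (9) and Serre vanishing, there is a very ample divisor $D$ such that, for $D_j=D+jE$ and $0\le j<m_0$,
$$H^0(Y,D_{j+1})=\sum_{\sigma=(u,f)\in\Sigma}f\,H^0\big(Y,\mathcal I_\sigma(D_j)\big).$$
We claim that, for these $j$, any $r\in K$ and any $\gamma$,
$$r\,H^0(D_j)\subset R_\gamma\quad\Longrightarrow\quad r\,H^0(D_{j+1})\subset R_{\gamma+\beta}.\tag{10}$$
Let $\sigma=(u,f)\in\Sigma$ have level $Q$ and associated map $\psi$. If $z\in H^0(\mathcal I_\sigma(D_j))$, then both $z$ and $zu$ lie in $H^0(D_j)$. Hence
$$(rz)^Qu=(rz)^{Q-1}(rzu)\in R_{Q\gamma}.$$
Applying $\psi$ gives $rzf\in R_{\gamma+\beta}$. This proves (10).

**Iteration.** Some $R_\gamma$ is birational, so clearing denominators gives $r\ne0$ and $\gamma_0$ with $rH^0(D)\subset R_{\gamma_0}$. Applying (10) $m_0$ times gives $rzH^0(D)\subset R_{\gamma_0+m_0\beta}$ for every $z\in W$. We can now repeat with $rz$ in place of $r$. After absorbing one nonzero element of $H^0(D)$ into $r$, we obtain
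$$r\,W^j\subset R_{\gamma_0+jm_0\beta}\qquad\text{for all }j\ge0.\tag{11}$$

**Removing $\gamma_0$.** Take $\psi$ and $Q$ from (b) for this $\gamma_0$. Since $W$ is birational and $K/K^Q$ is finite, $W^{Qj}$ spans $K$ over $K^Q$ for large $j$. So there is $h\in W^{Qj}$ with $f:=\psi(rh)\ne0$. By (11) and (b), every $z\in W$ satisfies
$$zf=\psi(rhz^Q)\in R_{((j+1)m_0+1)\beta}.$$
This space contains $fW$, so it is birational. ∎

## 4. Rational curves at a base-locus threshold

Let $X$ be a normal projective variety, $H$ an effective very ample divisor, and $T$ a Weil divisor. Let $Z\subset X$ be a subvariety whose generic point $\xi$ lies outside $\operatorname{Supp}H\cup\operatorname{Supp}T$. We allow $Z=X$. Write $(\mathcal O,\mathfrak m)$ for the local ring at $\xi$, and put $K=k(Z)$ and $d=\dim Z$.

For $\gamma=(a,b)\in\mathbb Z^2$ put
$$A_\gamma=H^0(X,aH-bT)\subset\mathcal O,\qquad R_\gamma=\text{the image of }A_\gamma\text{ in }K.$$
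The *slope* of $\gamma$ is $b/a$. Whenever we speak of a slope, we assume $a>0$. Let
$$t=\sup\{\text{slope of }\gamma:\ R_\gamma\neq0\}.$$
Choose $a_0>0$ with $\mathcal O_X(a_0H-T)$ globally generated. Then $R_{(a_0,1)}\ne0$, so $t>0$. Throughout this section we assume $t<\infty$, and we put
$$\ell(a,b)=b-ta.$$

**Lemma 4.1.** *Let $t'>0$, and let $\gamma_-=(a_-,b_-)$ have slope greater than $t'$, with $R_{\gamma_-}\neq0$. There is a constant $c$ such that, whenever $a>c$ and $0\le b\le t'a$,*
$$R_{(a,b)}\supset r\,R_{\gamma_-}^{\,j}R_{(1,0)}^{\,i}$$
*for some $r\in K^\times$, $j\ge0$ and $i\ge1$ with $ja_-+i\ge a-c$.*

*Proof.* Write $b=jb_-+j'$ with $0\le j'<b_-$. Then $(a,b)=j\gamma_-+j'(a_0,1)+i(1,0)$, where
$$i\ge a(1-t'a_-/b_-)-a_0b_- .$$
This is positive for large $a$, and $ja_-+i=a-j'a_0$. Take any nonzero $r\in R_{(a_0,1)}^{\,j'}$. ∎

**Proposition 4.2.** *Assume the following.*

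*(i) For some $\gamma_+$ of slope greater than $t$, the ideal $A_{\gamma_+}\mathcal O$ contains a power of $\mathfrak m$.*

*(ii) There are vectors $\theta\in\mathbb Z^2$ with $\ell(\theta)$ arbitrarily large, for each of which there are $q$ and a $q^{-1}$-linear map $\Phi:k(X)\to k(X)$ with*
$$\Phi(\mathcal O)=\mathcal O,\qquad\Phi(A_{q\gamma-\theta})\subset A_\gamma\quad\text{for all }\gamma.$$

*Then $d>0$, and there is $t_1<t$ with the following property. If $\gamma_-=(a_-,b_-)$ has slope greater than $t_1$ and $R_{\gamma_-}\ne0$, then there are $j\ge0$ and $i\ge1$ such that, for $G=R_{\gamma_-}^{\,j}R_{(1,0)}^{\,i}$, every closed point of $V_G$ lies on a rational curve of degree less than $ja_-+i$.*

*Proof.* Put $\mathfrak b=A_{\gamma_+}\mathcal O$. Since $R_{\gamma_+}=0$, we have $\mathfrak m^c\subset\mathfrak b\subset\mathfrak m$ for some $c\ge1$.

**Step 1: no $R_\gamma$ of slope at least $t$ is a birational system.** This is a variant of an argument in [BCL].

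Suppose $R_\gamma$ is birational, with $\gamma=(a,b)$ of slope at least $t$. Then the slope equals $t$. For large $m$, the vector $m\gamma-\gamma_+$ has slope in $(0,t)$. By Lemma 4.1, $R_{m'(m\gamma-\gamma_+)}\ne0$ for some $m'>0$. Replace $\gamma$ by $m'm\gamma$. Then $R_\gamma$ is still birational, and $A_\gamma$ contains generators of $\mathfrak b^{m'}$.

Choose $s\in A_\gamma$ that is a unit in $\mathcal O$. Let $X'$ be the complement of the support of the effective divisor $\operatorname{div}(s)+aH-bT$. Then $\xi\in X'$, and
$$B_1:=k[A_\gamma/s]\ \subset\ B_2:=\bigcup_{i\ge0}A_{i\gamma}/s^i=H^0(X',\mathcal O_{X'}).$$
The ring $B_2$ is integrally closed in $k(X)$.

Consider the morphism $X'\to\operatorname{Spec}B_1$. The local ring of its fibre at $\xi$ is Artinian, and the residue field extension at $\xi$ is trivial. So the morphism is quasi-finite at $\xi$. By Zariski's Main Theorem [St, Tag 00Q9], every element of $\mathcal O$ is a quotient of two elements integral over $B_1$, with denominator a unit of $\mathcal O$.

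Hence there is $u\in B_2$, a unit of $\mathcal O$, with $uA_{(1,0)}\subset B_2$. For large $i$ we get $s^iuA_{(1,0)}\subset A_{i\gamma}$. Since $|H|$ is base point free, $s^iu\in A_{i\gamma-(1,0)}$. This element is a unit at $\xi$, and its degree has slope greater than $t$. That contradicts the definition of $t$.

**Step 2: restricting a Cartier operator to $Z$.** This is F-adjunction in the sense of Schwede [Sc]; compare [CTX].

Choose $a_1>0$ such that $A_{(a_1,0)}\cap\mathfrak m$ generates $\mathfrak m$. Take $\theta,\Phi,q$ as in (ii) with $\ell(\theta)>cta_1$. The ideal
$$I=\{z\in\mathcal O:\Phi(z\mathcal O)\subset\mathfrak m\}$$
is proper. It contains the $q$-th powers of the elements of $\mathfrak m$, hence a power of $\mathfrak m$.

Let $z_1\notin I$ be a product of $\nu\ge0$ elements of $A_{\gamma_+}$, with $\nu$ maximal. Then $z_1\mathfrak b\subset I$. Let $z_2$ be a product of $\nu'\ge0$ elements of $A_{(a_1,0)}\cap\mathfrak m$ such that $z=z_1z_2\notin I$, with $\nu'$ maximal. Then $\nu'<c$ and $z\mathfrak m\subset I$.

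Thus $\Phi(z\,\cdot)$ preserves $\mathfrak m$ and induces a nonzero $q^{-1}$-linear map $\phi:K\to K$. Put
$$\theta'=\theta+\nu\gamma_++\nu'(a_1,0),\qquad\bar\theta=\theta'/(q-1).$$
Then $\ell(\bar\theta)>0$, and $\phi(R_{q\gamma-\theta'})\subset R_\gamma$ for all $\gamma$. The map $\phi$ is surjective, so its iterates are nonzero. For $Q=q^m$ they satisfy
$$\phi^m\big(R_{Q\gamma-(Q-1)\bar\theta}\big)\subset R_\gamma\quad\text{for all }\gamma.\tag{12}$$

**Step 3: applying Theorem 3.1.** Whether $t$ is rational or not, there are arbitrarily large integers $a$ with $\lceil ta\rceil-ta<\ell(\bar\theta)$. For such an $a$ put
$$\beta=(a,\lceil ta\rceil),\qquad\mu=(\mu_1,\mu_2)=\beta-\bar\theta.$$
Take $a$ so large that $\mu_1>2d$ and $\mu_2>0$. We have $\ell(\mu)<0\le\ell(\beta)$. Put $t_1=\mu_2/\mu_1$, so that $0<t_1<t$.

We first check hypothesis (b) of Theorem 3.1. Given $\gamma_0$, the slope of the integral vector $Q\beta-(Q-1)\bar\theta-\gamma_0$ tends to $t_1$ as $Q=q^m\to\infty$. By Lemma 4.1, for large $m$ there is a nonzero $r\in R_{Q\beta-(Q-1)\bar\theta-\gamma_0}$. By (12), the map $\psi=\phi^m(r\,\cdot)$ satisfies (b).

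If $d=0$, then $K=R_{(0,0)}=k$, and (b) with $\gamma=\gamma_0=0$ gives $R_\beta=K$. This contradicts Step 1. So $d>0$.

Now let $\gamma_-$ be as in the statement. Apply Lemma 4.1 with $t'=t_1$ to the integral vector $(Q-1)\mu$, where $Q=q^m$ is large. Since $\mu_1>2d$, we obtain $G=R_{\gamma_-}^{\,j}R_{(1,0)}^{\,i}$ and $r\ne0$ with
$$rG\subset R_{(Q-1)\mu},\qquad i\ge1,\qquad ja_-+i>2d(Q-1).$$
The system $G$ is birational because $H$ is very ample. By (12),
$$\phi^m(rG\,R_{Q\gamma+\beta})\subset R_{\gamma+\beta}\quad\text{for all }\gamma.$$
So (a) holds for the $Q^{-1}$-linear map $\phi^m(r\,\cdot)$.

By Step 1, the conclusion of Theorem 3.1 is false. Hence (c) fails: every closed point of $V_G$ lies on a rational curve of degree at most $2d(Q-1)<ja_-+i$. ∎

## 5. Proofs of the main results

Sharp F-purity enters only through the following lemma.

**Lemma 5.1.** *Let $(X,\Delta)$ be sharply F-pure at a point $\xi$, not necessarily closed. Let $r(K_X+\Delta)$ be Cartier, let $D\sim-r(K_X+\Delta)$, and let $H$ be an ample Cartier divisor. There is an integer $c_0$ such that, for arbitrarily large $m$, there are $e>0$ and a map*
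$$\Phi:F^e_*\mathcal O_X(mD-c_0H)\to\mathcal O_X$$
*that is surjective at $\xi$.*

*Proof.* Choose $c_0$ so that $\mathcal O_X(\lfloor-r'(K_X+\Delta)\rfloor+c_0H)$ is globally generated for all $0\le r'<r$.

Composing a local splitting with itself shows that the splitting in the definition of sharp F-purity exists at $\xi$ for arbitrarily large $e$. For such an $e$, put $q=p^e$ and write $q-1=mr+r'$ with $0\le r'<r$. Put $P=mD-c_0H$. Duality for Frobenius gives
$$\mathcal Hom\big(F^e_*\mathcal O_X(P+\lceil(q-1)\Delta\rceil),\mathcal O_X\big)\cong F^e_*\mathcal O_X\big(\lfloor-r'(K_X+\Delta)\rfloor+c_0H\big).$$
So every germ at $\xi$ of such a map is a finite sum $\sum\Phi_i(a_i\,\cdot)$, with $\Phi_i$ global and $a_i\in\mathcal O_{X,\xi}$.

One such germ sends a local generator of $\mathcal O_X(P)$ to $1$. Hence some $\Phi_i$, restricted to $F^e_*\mathcal O_X(P)$, is surjective at $\xi$. ∎

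A map $\Phi:F^e_*\mathcal O_X(P)\to\mathcal O_X$ extends to a $q^{-1}$-linear map on $k(X)$. Checking in codimension one shows that
$$\Phi\big(H^0(X,qN+P)\big)\subset H^0(X,N)\quad\text{for every Weil divisor }N.\tag{13}$$

**Proposition 5.2.** *Let $-(K_X+\Delta)$ be ample. Let $S\subset X$ be a nonempty closed set that is disjoint from $\mathrm{NF}(X,\Delta)$ and from some nonzero effective Weil divisor $T$. Then some rational curve meets $S$ and is not contained in $S$.*

*Proof.* Take a very ample divisor $H\sim-r(K_X+\Delta)$. For $\gamma=(a,b)$, let $\mathrm{Bs}(\gamma)$ be the base locus of $|aH-bT|$ in $X\setminus\operatorname{Supp}T$.

Let $t_0$ be the supremum of the slopes of those $\gamma$ with $\mathrm{Bs}(\gamma)\cap S=\emptyset$. It is positive because $\mathcal O_X(aH-T)$ is globally generated for large $a$. It is finite because $T\cdot H^{\dim X-1}>0$.

Suppose $(a,b)$ and $(a',b')$ have slope greater than $t_0$. Then so does $(aa',\min\{a'b,ab'\})$, and its base locus is contained in both of theirs, since $T$ is effective. By noetherianity, among all vectors of slope greater than $t_0$ there is one, $\gamma_+$, whose base locus is contained in all the others.

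By the definition of $t_0$, there is a closed point $x\in\mathrm{Bs}(\gamma_+)\cap S$. Let $Z$ be the closure of a component of $\mathrm{Bs}(\gamma_+)$ through $x$, with generic point $\xi$. Choose $H$ effective in its linear system, with $\xi\notin H$.

We are in the setting of Section 4, and $t=t_0$. Indeed, $R_\gamma=0$ when $\gamma$ has slope greater than $t_0$, and $R_\gamma\ne0$ when $x\notin\mathrm{Bs}(\gamma)$.

Hypothesis (i) of Proposition 4.2 holds because $\xi$ is a generic point of $\mathrm{Bs}(\gamma_+)$. The pair is sharply F-pure at $x$, hence at $\xi$. Lemma 5.1 with $D=H$, together with (13), gives the maps in (ii) with $\theta=(c_0-m,0)$. Here $\ell(\theta)=t(m-c_0)$ is arbitrarily large.

Choose $\gamma_-=(a_-,b_-)$ of slope greater than $t_1$ with $\mathrm{Bs}(\gamma_-)\cap S=\emptyset$. Let $G=R_{\gamma_-}^{\,j}R_{(1,0)}^{\,i}$ be given by Proposition 4.2. Since $i\ge1$, the variety $V_G$ is the closure of the graph of the rational map on $Z$ defined by $R_{\gamma_-}^{\,j}$. The projection $V_G\to Z$ is therefore an isomorphism over a neighbourhood of $Z\cap S$. Over that neighbourhood, $\mathcal O_{V_G}(1)$ is the restriction of $\mathcal O_X((ja_-+i)H)$.

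There is a rational curve $\Gamma\subset V_G$ of degree less than $ja_-+i$ through the point above $x$. Its image in $Z$ is a rational curve through $x$. If that image were contained in $S$, the degree of $\Gamma$ would be $(ja_-+i)\,H\cdot\Gamma\ge ja_-+i$. So the image is not contained in $S$. ∎

**Proof of Theorem A.** Put $N=\mathrm{NF}(X,\Delta)$. First assume that $k$ is uncountable, and take $\pi:X^0\to Y^0$ as in (F4). If $Y^0$ is a point, then $X^0=X$ is RCC, and both assertions hold.

Otherwise let $S$ be a very general fibre. Choose a nonzero effective Cartier divisor on an affine neighbourhood of $\pi(S)$ that avoids $\pi(S)$. The closure $T$ of its preimage is a nonzero effective divisor on $X$, disjoint from $S$. Every rational curve meeting $S$ lies in $S$. So Proposition 5.2 shows that $S$ meets $N$.

If $N=\emptyset$, this is a contradiction, so $X$ is RCC. If $N\neq\emptyset$, it shows that a very general point of $X$ is joined to $N$ by a chain of rational curves. By (F2) and uncountability, there is then a single $\delta$ such that every point is joined to $N$ by a chain of degree at most $\delta$. In the same way, if $X$ is RCC, there is a single $\delta$ such that any two points are joined by a chain of degree at most $\delta$.

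For arbitrary $k$, extend to an uncountable algebraically closed field $k'$. Local splittings persist, so the pair is sharply F-pure outside $N_{k'}$. The statements with bounded degree just proved descend to $k$ by (F2). ∎

**Proof of Corollary B.** By Kodaira's lemma there is an effective Cartier divisor $E$ such that $-(K_X+\Delta+\epsilon E)$ is ample for all small rational $\epsilon>0$. By strong F-regularity and quasi-compactness, $(X,\Delta+\epsilon E)$ is sharply F-pure for small $\epsilon$. Apply Theorem A. ∎

**Proof of Theorem C.** Let $Z$ be such a component, with generic point $\xi$. Choose $r>0$, an effective very ample divisor $H\sim rM$, and a Cartier divisor $T\sim-r(K_X+\Delta)$, with supports avoiding $\xi$. For $b>0$ we have
$$aH-bT\sim br\Big(K_X+\Delta+\frac abM\Big).$$

By definition, $\mathbf B_+(K_X+\Delta+M)$ is the stable base locus of $K_X+\Delta+(1-\epsilon)M$ for all small rational $\epsilon>0$. It is contained in that stable base locus for every rational $\epsilon>0$. Hence $t\le1$. Moreover, hypothesis (i) of Proposition 4.2 holds with $\gamma_+$ a sufficiently divisible multiple of $(1-\epsilon,1)$, for $\epsilon$ small.

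Lemma 5.1 with $D=T$, together with (13), gives the maps in (ii) with $\theta=(c_0,m)$. Here $\ell(\theta)=m-tc_0$ is arbitrarily large.

By Proposition 4.2, $\dim Z>0$ and a birational model of $Z$ is covered by rational curves of bounded degree. So $Z$ is uniruled. ∎
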